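\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{defin}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}

\begin{document}

\title[Oriented percolation with random layers]{Sharp phase transition for oriented percolation in a layered random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study oriented site and bond percolation on $\ZZ^d\times\ZZ_+$, $d\ge1$, when the probability of being open is constant on each horizontal layer and its values on different layers are i.i.d. We prove that the phase transition is sharp, in every dimension and for every strength of the disorder. Below the critical point the averaged survival probability decays exponentially, and above it the height of a finite cluster obeys a power-law bound. If $M_n$ is the expected number of vertices reached at height $n$, given the environment, then the critical point is the threshold for the condition $\sup_n\EE M_n^{-1/d}\le1$. For bonds of long range we compute this threshold. It converges to the solution of $\EE M_1^{-1/d}=1$, and not to the threshold $\EE\log M_1=0$ of the limiting branching process.
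\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Fix $d\ge1$ and a finite nonempty set $\cN\subset\ZZ^d$. In $\ZZ^d\times\ZZ_+$ a {\it step} leads from $(x,n-1)$ to $(x+e,n)$, where $e\in\cN$, and $H_n=\ZZ^d\times\{n\}$ is the $n$-th {\it layer}. The {\it environment} is a sequence $\om=(p_n)_{n\ge1}$ of independent variables with a common law $\mu$ on $[0,\infty)$; a value larger than one has the same effect as the value one. In the {\it site model} each vertex of $H_n$ is open with probability $p_n$, and a step is open when its endpoint is. In the {\it bond model} each step ending in $H_n$ is open with probability $p_n$. Given $\om$, these choices are independent. Unless we say otherwise, our statements apply to both models.

We write $P_\om,E_\om$ for probability and expectation given $\om$, and $\PP,\EE$ for their averages. Let $\xi_n$ be the set of $x$ such that a path of open steps leads from the origin to $(x,n)$, and put
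\[
\tau=\inf\{n:\xi_n=\emptyset\},\qquad \Theta=\PP(\tau=\infty),\qquad M_n=E_\om|\xi_n| .
\]
We say that $\mu$ {\it percolates} if $\Theta>0$, and that it has {\it exponential decay} if, for some $c,C>0$ and all $n$,
\begin{equation}\label{exp}
\PP(\tau>n)\le Ce^{-cn}.
\end{equation}
The law of $p_1+\ep$ is denoted by $\mu+\ep$.

Kesten, Sidoravicius and Vares \cite{KSV} considered the site model with $d=1$ and $\cN=\{-1,1\}$, where $p_n=p_B$ with probability $\de$ and $p_n=p_G$ otherwise. They proved that it percolates if $p_G$ is supercritical, $p_B>0$ and $\de$ is small enough. One would like to know where the percolating phase ends and what lies beyond it. As correlations do not decay along the layers, there could be an intermediate phase, in which all clusters are finite but their height has a heavy tail. Our main result is that this never happens.

\begin{thm}\label{main}
Let $d$, $\cN$ and $\mu$ be arbitrary. If $\mu$ does not have exponential decay, then for every $\ep>0$ the law $\mu+\ep$ percolates, and under this law, for some $c,C>0$ and all $n\ge1$,
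\begin{equation}\label{pol}
\PP(n<\tau<\infty)\le Cn^{-c}.
\end{equation}
In particular, let $p_n=\la m_n$, where the $m_n$ are i.i.d.\ and bounded away from zero, and let $\la_c=\inf\{\la:\Theta>0\}$. Then \eqref{exp} holds for all $\la<\la_c$, and \eqref{pol} holds for all $\la>\la_c$.
\end{thm}

The power law in \eqref{pol} cannot in general be replaced by a faster decay. This, and the application to the model of \cite{KSV}, are explained in Section \ref{conclusion}. The next theorem characterizes the critical point.

\begin{thm}\label{criterion}
The following are equivalent:

{\rm(i)} $\mu$ has exponential decay;

{\rm(ii)} $\EE\log M_n<0$ for some $n$;

{\rm(iii)} $\EE M_n^{-1/d}>1$ for some $n$.

\noindent For the family $p_n=\la m_n$ of Theorem \ref{main},
\begin{equation}\label{formula}
\la_c=\inf\big\{\la:\ \EE M_n^{-1/d}\le1\text{ for all }n\ge1\big\}.
\end{equation}
\end{thm}

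When the range is long, the condition with $n=1$ already gives the right answer.

\begin{thm}\label{longrange}
Consider the bond model with $\cN=[-R,R]^d\cap\ZZ^d$ and $p_n=\la m_n/(2R+1)^d$, where the $m_n$ are i.i.d.\ with values in a compact subset of $(0,\infty)$. Let $\Theta_R(\la)$ be its percolation probability, and let $\Theta_\infty(\la)$ be the survival probability of the branching process whose $n$-th offspring law is Poisson with mean $\la m_n$. Put
\[
\la_*=\big(\EE m_1^{-1/d}\big)^d .
\]
If $\la<\la_*$, then $\Theta_R(\la)=0$ for every $R$. If $\la>\la_*$, then
\[
\lim_{R\to\infty}\Theta_R(\la)=\Theta_\infty(\la)>0 .
\]
\end{thm}

The branching process survives exactly when $\la>\exp(-\EE\log m_1)$; see \cite{SW}. This number is strictly smaller than $\la_*$ unless $m_1$ is constant. Thus, for any genuine disorder and in any dimension, the mean-field approximation gives the wrong critical point, and the limit of $\Theta_R$ jumps at $\la_*$. For $d=1$ it is the harmonic mean of the growth factors $\la m_n$, and not their geometric mean, which has to exceed one. It also follows that $1/d$ cannot be replaced by a larger exponent in Theorem \ref{criterion}. We do not decide here whether there is percolation at $\la_c$.

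\medskip

These results are connected with three lines of earlier work.

\noindent$\bullet$ For layers transversal to the direction of growth, the rigorous work that we know concerns the planar model and gives sufficient conditions for percolation. After \cite{KSV}, a simpler multi-scale scheme was developed by Hil\'ario, S\'a, Sanchis and Teixeira \cite{HSST}. Recently Leproult and Vares \cite{LV} proved percolation for every $\de<1$ when $p_B$ is critical and $p_G$ is supercritical. They use the speed of the right edge of the process, a tool which is available for nearest-neighbour steps in the plane (see \cite{Du}) but not in our generality.

\noindent$\bullet$ In statistical physics the model is known as directed percolation with temporal disorder \cite{Je}. The non-rigorous renormalization theory of Vojta and Hoyos \cite{VH,BVH} predicts that, at the transition, drops of the density by a factor $x$ occur with frequency about $x^{-1/d}$. Theorems \ref{criterion} and \ref{longrange} give a rigorous meaning to this exponent. Without disorder, convergence of the long-range critical point to that of the branching process goes back to \cite{BDS}.

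\noindent$\bullet$ Sharpness for Bernoulli percolation is due to Menshikov \cite{Me} and to Aizenman and Barsky \cite{AB}; see also \cite{DT,DRT}. These proofs do not apply to our averaged law, since an exploration which reaches height $n$ has obtained information on every layer below. For fixed $\om$ there is independence, but the estimates are not uniform in the starting layer.

\medskip

The proof of Theorem \ref{main} occupies Sections \ref{decay}--\ref{conclusion}. If there is no exponential decay, the argument of Duminil-Copin and Tassion \cite{DT} can be applied from some, possibly rare, starting layers. Talagrand's inequality \cite{Ta}, with an averaging device as in \cite{BKS}, shows that after a small improvement of $\mu$ these layers can be chained together. This gives $\PP(\tau>n)=n^{-o(1)}$. We then restart the process whenever it dies. The probability of a restart at time $n$ turns out to be monotone, both in $n$ and in $\mu$. It is therefore at most $n^{-1+o(1)}$, and a further improvement raises it to a power larger than one, in the manner of \cite[Theorem 2.38]{Gr}.

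Theorem \ref{longrange} is proved in Sections \ref{renorm} and \ref{long} by iterating a single renormalization step. From \cite{KSV} we take the use of seeds and of many simultaneous attempts to cross a bad layer. From Basu and Sly \cite{BS} we take the idea of ending a block with a run of good sub-blocks and propagating a tail estimate for its crossing probability. The new feature is that every moment of order larger than $1/d$ can be propagated.

\section{Criteria for exponential decay}\label{decay}

\noindent{\bf Notation.} The objects which are independently open (vertices or steps, according to the model) are called {\it elements}. Let $R\ge1$ be an integer with $\cN\subset[-R,R]^d$, and put $v_n=(2Rn+1)^d$, so that $|\xi_n|\le v_n$. For $t\le n$, let $\theta_{t,n}$ be the $P_\om$-probability that an open path leads from $(0,t)$ to $H_n$, and let $M_{t,n}$ be the expected number of vertices of $H_n$ so reached. We write
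\[
g_n=g_n(\mu)=\EE\theta_{0,n}=\PP(\tau>n).
\]
Conditioning on the layers up to $H_k$, where $t\le k\le n$, gives
\begin{equation}\label{basic}
\theta_{t,n}\le M_{t,n}\le v_{n-t}\theta_{t,n},\qquad M_{t,n}\le M_{t,k}M_{k,n},\qquad \theta_{t,n}\ge\theta_{t,k}\theta_{k,n}.
\end{equation}

Write $\mu\preceq\mu'$ if $\int f\,d\mu\le\int f\,d\mu'$ for every bounded, nondecreasing and concave $f$ on $[0,\infty)$. This holds in particular if $\mu'$ stochastically dominates $\mu$.

\begin{lemma}\label{concave}
If $\mu\preceq\mu'$, then $g_n(\mu)\le g_n(\mu')$ for all $n$.
\end{lemma}

\begin{proof}
Fix $1\le i\le n$ and condition on the elements of all layers other than the $i$-th. A path to $H_n$ uses exactly one element of layer $i$. The conditional probability of reaching $H_n$ is therefore $1-(1-p_i\wedge1)^N$, where $N$ counts the elements of that layer which would complete an open path. So $\theta_{0,n}$ is nondecreasing and concave in each $p_i$. Now replace $\mu$ by $\mu'$ in one layer at a time.
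\end{proof}

\begin{proof}[Proof of the equivalences in Theorem \ref{criterion}]
If (i) holds, then $\EE M_n\le v_ng_n<1$ for large $n$. Jensen's inequality gives (ii), and also shows that (ii) implies (iii).

Assume (ii). Since $(M_n^t-1)/t$ decreases to $\log M_n$ as $t\downarrow0$, we have $\EE M_n^t<1$ for some $t\in(0,1]$. By \eqref{basic} and the independence of the layers,
\[
g_{kn}\le\EE(1\wedge M_{kn})\le\EE M_{kn}^t\le(\EE M_n^t)^k,
\]
which gives (i).

Finally assume (iii). There are $s\in(0,1/d)$ and $\eta>0$ such that the bounded variable $Y=-\log(M_n\vee\eta)$ satisfies $\EE e^{sY}>1$. If $I$ is its Cram\'er transform, then $\sup_a(sa-I(a))>0$. By Cram\'er's theorem and \eqref{basic} there is an $a>0$ such that
\[
\PP(M_{kn}\le e^{-ak})\ge e^{-sak}\quad\text{for all large }k .
\]
Cut the time axis into stretches of $kn$ layers, and call the stretch from $t$ to $t+kn$ a {\it barrier} if $M_{t,t+kn}\le e^{-ak}$. Group the stretches into windows of $T=kn\lceil ke^{sak}\rceil$ layers. Fix an integer $J$ with $(J+1)ds<J$.

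With probability at least $1-Je^{-k}$, each of the first $J$ windows contains a barrier. If we choose one in each window, the rest of $[0,JT]$ consists of $J+1$ intervals of length at most $2T$. On this event, then, $M_{JT}\le v_{2T}^{J+1}e^{-Jak}$. In any case $M_{JT}\le v_{JT}$. As $\log v_{2T}=dsak+O(\log k)$, we find
\[
\EE\log M_{JT}\le\big((J+1)ds-J\big)ak+o(k),
\]
which is negative for large $k$. This is (ii).
\end{proof}

\section{From slow decay to percolation. Step 1: favourable layers}\label{step1}

In this section we prove the following.

\begin{prop}\label{subpol}
Let $\nu$ be a finitely supported law on $[0,1]$ which does not have exponential decay, and let $0<\ep<1/4$. Then $g_n(\nu+3\ep)=n^{-o(1)}$ as $n\to\infty$.
\end{prop}

Given $t\ge0$ and $n\ge1$, call a finite set $S$ {\it admissible} if
\[
(0,t)\in S\subset H_t\cup\dots\cup H_{t+n-1}.
\]
An {\it exit} of $S$ is a step $v\to z$ with $v\in S$ and $z\notin S$. Following \cite{DT}, put
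\[
\varphi_\om(S)=\sum_{\text{exits }v\to z}P_\om\big(\text{an open path inside $S$ leads from $(0,t)$ to $v$}\big).
\]

\begin{defin}
The time $t$ is $n$-{\em favourable} for $\om$ if $\varphi_\om(S)\ge1/2$ for every admissible set $S$.
\end{defin}

This is an increasing property of $p_{t+1},\dots,p_{t+n-1}$. We denote by $\om'$ the environment $p_i'=p_i+\ep(1-p_i)$, and by $\theta'_{t,n}$ the corresponding survival probabilities.

\begin{lemma}\label{fav}
{\rm(a)} If no time in $[0,Kn)$ is $n$-favourable for $\om$, then $\theta_{0,Kn}\le2^{-K}$.

{\rm(b)} If $t$ is $n$-favourable for $\om$, then $\theta'_{t,t+n}\ge\ep/(2|\cN|)$.
\end{lemma}

\begin{proof}
(a) Let $t\le(K-1)n$ and choose an admissible $S$ with $\varphi_\om(S)<1/2$. Decompose a path from $(0,t)$ to $H_{Kn}$ at its first exit from $S$. The parts before and after the exit use different layers, so
\[
\theta_{t,Kn}\le\tfrac12\max_{t<t'\le t+n}\theta_{t',Kn}.
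\]
Backward induction on $t$ gives $\theta_{t,Kn}\le2^{-\lfloor(Kn-t)/n\rfloor}$.

(b) Let $f(u)$ be the probability that $(0,t)$ is connected to $H_{t+n}$ in the environment $1-(1-p_i)e^{-u}$, $u\ge0$. The time $t$ is $n$-favourable for this environment too. By Russo's formula, $f'(u)$ is the expected number of closed pivotal elements.

Consider the finitely many vertices which can be reached from $(0,t)$ in at most $n$ steps, and let $\cS$ be the set of those from which no open path leads to $H_{t+n}$. We have $\cS=S$ exactly when all exits of $S$ are closed, and each of these vertices which is not in $S\cup H_{t+n}$ has an open step to a vertex outside $S$. This event is determined by steps ending outside $S$. It is thus independent of the paths inside $S$.

Suppose that $\cS=S\ni(0,t)$, that $v\to z$ is an exit, and that $v$ is reached from $(0,t)$ inside $S$. Then the element which governs this exit is closed and pivotal. An element governs at most $|\cN|$ steps. Summing over $S$ gives
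\[
f'(u)\ge\frac{1-f(u)}{2|\cN|}.
\]
Integrating up to $e^{-u}=1-\ep$, we get $\theta'_{t,t+n}\ge1-(1-\ep)^{1/(2|\cN|)}\ge\ep/(2|\cN|)$.
\end{proof}

Part (a) will provide $n$-favourable times at intervals somewhat longer than $n$. In order to chain them we need intervals much shorter than $n$. For this we use Talagrand's inequality \cite{Ta}, in its version for finite product spaces \cite{CL}. Let $G$ be a real function of finitely many i.i.d.\ variables with finitely many values, and let $\Delta_iG=G-\EE_iG$, where $\EE_i$ averages over the $i$-th variable. Then
\begin{equation}\label{tal}
\operatorname{Var}G\le C\sum_i\frac{\|\Delta_iG\|_2^2}{1+\log(\|\Delta_iG\|_2/\|\Delta_iG\|_1)},
\end{equation}
where $C$ depends only on a lower bound for the masses of the atoms.

Let $\nu^r$ be the law obtained from $\nu$ by replacing the value by $1$ with probability $r$.

\begin{lemma}\label{window}
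Fix an integer $A\ge2$. Let $W_\ell$ be the event that $[0,\ell)$ contains an $A\ell$-favourable time. For all large $\ell$, its probability under $\nu^{2\ep}$ is at least $1/8$.
\end{lemma}

\begin{proof}
Let $w(r)$ be the probability of $W_\ell$ under $\nu^r$; it is nondecreasing in $r$. Put $n=A\ell$ and $K=\lceil\log^2n\rceil$. If the hypothesis of Lemma \ref{fav}(a) had probability at least $1/2$ under $\nu$, we would have
\[
\EE\log M_{Kn}\le\log v_{Kn}-\tfrac12K\log2<0
\]
for large $\ell$. This is excluded by the equivalence of (i) and (ii) in Theorem \ref{criterion}. Covering $[0,Kn)$ by $AK$ intervals of length $\ell$, we conclude that
\begin{equation}\label{w0}
w(\ep)\ge w(0)\ge1/(2AK).
\end{equation}

Now work under $\nu^r$ with $\ep\le r\le2\ep$, so that the constant in \eqref{tal} is uniform. Let $I_j$ be the probability that $W_\ell$ fails but would occur if $p_j$ were replaced by $1$, and put $I=\sum_jI_j$. Differentiation gives $w'(r)=I/(1-r)\ge I$. Define
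\[
G=\frac1\ell\sum_{u=0}^{\ell-1}\mathbf 1\big\{[u,u+\ell)\text{ contains an $n$-favourable time}\big\}.
\]
Then $\EE G=w(r)$. There are $\ell$ consecutive times each of which belongs to at least half of the intervals $[u,u+\ell)$, so $\PP(G\ge1/2)\ge w(r)$. Hence
\begin{equation}\label{var}
\operatorname{Var}G\ge w(r)/4-w(r)^2\ge w(r)/8\quad\text{if }w(r)\le1/8 .
\end{equation}

Let $G^{(i)}\ge G$ be obtained from $G$ by setting $p_i=1$. By stationarity,
\[
a_i:=\|\Delta_iG\|_1\le2\,\EE(G^{(i)}-G)=\frac2\ell\sum_{u=0}^{\ell-1}I_{i-u}.
\]
Thus $a_i\le2I/\ell$ and $\sum_ia_i\le2I$. We also have $\|\Delta_iG\|_2^2\le a_i$, and $x^2/(1+\log(x/a_i))$ is increasing for $x\ge a_i$. So the $i$-th term in \eqref{tal} is at most $a_i/(1+\frac12\log(1/a_i))$. If $I\le\sqrt\ell$, it follows that $\operatorname{Var}G\le8CI/\log\ell$. Together with \eqref{var} this gives
\[
w'(r)\ge c\,w(r)\log\ell\quad\text{whenever }w(r)\le1/8,
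\]
with $c>0$ independent of $\ell$ and $r$. If $I>\sqrt\ell$ the same bound is obvious. Therefore $w(2\ep)\ge\min\{1/8,\ \ell^{c\ep}w(\ep)\}$, and \eqref{w0} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{subpol}]
Let the $p_i$ have law $\nu^{2\ep}$, and let $\nu'$ be the law of $p_1'$. If $t<\ell$ is $A\ell$-favourable, then by \eqref{basic} and Lemma \ref{fav}(b),
\[
\theta'_{0,A\ell}\ge\theta'_{0,t}\,\theta'_{t,t+A\ell}\ge\frac{\ep}{2|\cN|}\,\theta'_{0,\ell}.
\]
Both $W_\ell$ and $\theta'_{0,\ell}$ are increasing in $\om$. Harris' inequality and Lemma \ref{window} give
\[
g_{A\ell}(\nu')\ge\frac{\ep}{16|\cN|}\,g_\ell(\nu')\quad\text{for all large }\ell .
\]
The sequence $g_n(\nu')$ is positive and nonincreasing. Hence
\[
\limsup_{n\to\infty}\frac{-\log g_n(\nu')}{\log n}\le\frac{\log(16|\cN|/\ep)}{\log A},
\]
and $A$ is arbitrary. Finally, $\nu'$ is obtained from $\nu$ by replacing each value $p$ by a random value of mean at most $p+3\ep$. By Jensen's inequality $\nu'\preceq\nu+3\ep$, and Lemma \ref{concave} applies.
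\end{proof}

\section{From slow decay to percolation. Step 2: restarts}\label{step2}

For a finite set $A\subset\ZZ^d$, let $\Phi(A)$ be the random set reached from $A$ by the open steps of one new layer, whose parameter has law $\mu$. Put $A^*=A$ if $A\ne\emptyset$, and $\emptyset^*=\{0\}$. The {\it restarted process} is the Markov chain which moves from $A$ to $\Phi(A^*)$. Let $V_n(A)$ be the probability that it is empty after $n$ moves, starting from $A$:
\begin{equation}\label{rec}
V_0(A)=\mathbf 1\{A=\emptyset\},\qquad V_n(A)=\EE V_{n-1}(\Phi(A^*)).
\end{equation}
We write $u_n=u_n(\mu)=V_n(\emptyset)$. The visits to $\emptyset$ form a renewal process whose increments have the law of $\tau$. Consequently
\begin{equation}\label{renewal}
\sum_{k=0}^nu_kg_{n-k}=1,\qquad \Theta=\Big(\sum_{n\ge0}u_n\Big)^{-1},\qquad\PP(\tau=n)\le u_n .
\end{equation}

\begin{lemma}\label{monotone}
The function $V_n$ is nonincreasing with respect to inclusion. The number $u_n(\mu)$ does not increase when $n$ is increased or when $\mu$ is stochastically increased. Moreover, $u_n\le1/(ng_n)$.
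\end{lemma}

\begin{proof}
Each $V_n$ is translation invariant, and $V_0$ is nonincreasing. Suppose that $V_{n-1}$ is nonincreasing. If $\emptyset\ne A\subset B$, then $\Phi(A)\subset\Phi(B)$, so $V_n(A)\ge V_n(B)$. Also, for $x\in B$,
\[
V_n(\emptyset)=V_n(\{0\})=V_n(\{x\})\ge V_n(B).
\]
This proves the first assertion. Monotonicity in $\mu$ now follows from \eqref{rec} by induction. Since $u_n$ is the maximum of $V_n$, \eqref{rec} also gives $u_{n+1}\le u_n$. So each term of the first sum in \eqref{renewal} is at least $u_ng_n$.
\end{proof}

Let $\ga>1$, and let $\nu$ be a law with distribution function $F$. Denote by $\nu_\ga$ the law with distribution function $F^{1/\ga}$, and by $\nu_\ga^-$ the image of $\nu_\ga$ under the map
\[
h(p)=1-(1-p\wedge1)^{1/\ga}.
\]

\begin{lemma}\label{power}
For all $n$ we have $u_n(\nu)\le u_n(\nu_\ga^-)^\ga$.
\end{lemma}

\begin{proof}
If $X,X'\ge0$ satisfy $P(X>y)\le P(X'>y)^\ga$ for all $y\ge0$, then
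\begin{equation}\label{ms}
EX^\ga\le(EX')^\ga .
\end{equation}
Indeed, $J(y)=\int_0^yP(X'>z)\,dz$ is at least $yP(X'>y)$, whence
\[
EX^\ga\le\int_0^\infty\ga y^{\ga-1}P(X'>y)^\ga\,dy\le\int_0^\infty\ga J(y)^{\ga-1}J'(y)\,dy=J(\infty)^\ga .
\]

Let $f\ge0$ be a nonincreasing function of the states of finitely many elements of one layer, and let $E_p$ denote expectation when this layer has parameter $p$. The probability that an element is closed under $E_p$ is the $\ga$-th power of the same probability under $E_{h(p)}$. Applying \eqref{ms} to one element after another, we get $E_pf^\ga\le(E_{h(p)}f)^\ga$. Next, $E_{h(p)}f$ is nonincreasing in $p$, and the $\nu$-measure of a left half-line is the $\ga$-th power of its $\nu_\ga$-measure. One more application of \eqref{ms} gives
\begin{equation}\label{layer}
\int E_pf^\ga\,d\nu(p)\le\Big(\int E_pf\,d\nu_\ga^-(p)\Big)^\ga .
\end{equation}

Let $V_n$ and $V_n^-$ be the functions \eqref{rec} for $\nu$ and $\nu_\ga^-$. By Lemma \ref{monotone} we may take $f=V^-_{n-1}(\Phi(A^*))$ in \eqref{layer}. Thus $V_{n-1}\le(V^-_{n-1})^\ga$ implies $V_n\le(V_n^-)^\ga$. For $n=0$ there is equality, and the lemma follows.
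\end{proof}

\section{Conclusion of the proof of Theorem \ref{main}}\label{conclusion}

We may assume that $\mu$ is carried by $[0,1]$. It is enough to treat $\mu+6\ep$ with $\ep<1/4$. Let $\nu_0$ be the law of $1\wedge\ep\lceil p_1/\ep\rceil$. It is finitely supported and lies stochastically between $\mu$ and $\mu+\ep$, so it does not have exponential decay. Put $\nu=\nu_0+5\ep$. By Proposition \ref{subpol},
\begin{equation}\label{slow}
g_n(\nu-2\ep)=n^{-o(1)} .
\end{equation}

Let $a$ be the leftmost atom of $\nu$. The law $\nu_\ga$ has the same finite support as $\nu$. Choose $\ga>1$ so close to $1$ that $h(p)\ge(p-\ep)\wedge1$ for all $p$, and that the total variation distance between $\nu_\ga$ and $\nu$ is at most $\ep\nu(\{a\})$.

\smallskip
\noindent{\bf Claim.} $\nu-2\ep\preceq\nu_\ga-\ep$.
\smallskip

To see this, let $f$ be nondecreasing and concave, with right derivative $D$ at $a-\ep$. The atom $a$ alone shows that
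\[
\int\big(f(p-\ep)-f(p-2\ep)\big)\,d\nu(p)\ge\ep\nu(\{a\})D .
\]
The support of $\nu$ has diameter at most $1$, so the oscillation of $f(p-\ep)$ on it is at most $D$. Replacing $\nu$ by $\nu_\ga$ therefore changes the integral of $f(p-\ep)$ by at most $\ep\nu(\{a\})D$. This proves the claim.

By the claim, Lemma \ref{concave} and \eqref{slow},
\[
g_n(\nu^-_\ga)\ge g_n(\nu_\ga-\ep)\ge n^{-o(1)}.
\]
Lemmas \ref{monotone} and \ref{power} now give
\[
u_n(\mu+6\ep)\le u_n(\nu)\le\big(ng_n(\nu_\ga^-)\big)^{-\ga}\le n^{-\ga+o(1)} .
\]
Since $\ga>1$, it follows from \eqref{renewal} that $\mu+6\ep$ percolates and satisfies \eqref{pol}.

Now let $p_n=\la m_n$ with $m_n\ge m_*>0$, and let $\mu_\la$ be the law of $p_1$. Take $0<\la<\la'$ and $\ep=(\la'-\la)m_*$. Then $\mu_{\la'}$ stochastically dominates $\mu_\la+\ep$. If $\la'<\la_c$, the latter law does not percolate, so $\mu_\la$ has exponential decay. If $\la>\la_c$, then $\mu_{\la'}-\ep$ percolates, so $\mu_{\la'}$ satisfies \eqref{pol}. This proves Theorem \ref{main}. Formula \eqref{formula} follows from the equivalences proved in Section \ref{decay}.\qed

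\medskip

Let $\mu(p_B,\de)$ be the two-point law of \cite{KSV}, with $p_G$ fixed, $0<p_B<p_G$ and $0<\de<1$. We allow any $d$ and $\cN$.

\begin{coro}
Let $p_B<p_B'<p_G$. If $\mu(p'_B,\de)$ does not percolate, then $\mu(p_B,\de)$ satisfies \eqref{exp}. If $\mu(p_B,\de)$ percolates, then $\mu(p_B',\de)$ satisfies \eqref{pol}. For all but countably many $p_B$, \eqref{exp} holds for every $\de$ above the critical density $\de_c(p_B)$, and \eqref{pol} for every $\de$ below it.
\end{coro}

\begin{proof}
Put $\ep=\de(p_B'-p_B)$. The laws $\mu(p_B,\de)+\ep$ and $\mu(p_B',\de)$ have the same mean, and the atoms of the second lie between those of the first. Hence
\[
\mu(p_B,\de)+\ep\preceq\mu(p_B',\de)\quad\text{and}\quad\mu(p_B,\de)\preceq\mu(p_B',\de)-\ep .
\]
The first two assertions follow from Lemma \ref{concave} and Theorem \ref{main}. They imply the third at each continuity point of the monotone function $\de_c$.
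\end{proof}

\noindent{\bf Remark.} Suppose that $\mu$ percolates and that $\PP(|\cN|p_1\le z)>0$ for some $z<1$. With probability at least $n^{-C'}$, the $C\log n$ layers which follow $H_n$ all satisfy $|\cN|p_i\le z$. For large $C$ they kill any set of at most $v_n$ vertices with probability at least $1/2$. Hence $\PP(n<\tau<\infty)\ge\frac12\Theta n^{-C'}$ for large $n$, and the decay in \eqref{pol} is genuinely polynomial.

\section{Renormalization. Seeds and slabs}\label{renorm}

We use the supremum norm on $\ZZ^d$. Fix $s>1/d$ and an integer $\rho\ge2$.

\begin{defin}
A {\em scheme} consists of an integer $L\ge1$, a nonempty family of nonempty subsets of $Q_0=[0,L)^d\cap\ZZ^d$, called {\em seeds}, and an a.s.\ finite stopping time $\si\ge1$ for the sequence $(p_n)$. The seeds of the box $Q_x=Lx+Q_0$ are obtained by translation. A seed $A\subset Q_0$ {\em succeeds} if, for every $y$ with $|y|\le1$, all points of some seed of $Q_y$ are reached at time $\si$ by open paths from $A\times\{0\}$ which stay in $\bigcup_{|x|\le\rho}Q_x$. The {\em quality} of the scheme is the random variable
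\[
q=\min_AP_\om(A\text{ succeeds}).
\]
\end{defin}

Repeated use of the stopping rule $\si$ cuts the time axis into {\it slabs}, whose qualities $q_1,q_2,\dots$ are i.i.d.

\begin{prop}\label{finite}
There are $\eta_0,C_0>0$, depending only on $d,s,\rho$, with the following property. If a scheme satisfies $\EE q^{-s}\le1+\eta$ for some $\eta\in(0,\eta_0]$, then for each seed $A$ the $\PP$-probability of an infinite open path from $A\times\{0\}$ is at least $1-C_0\eta>0$. In particular, $\mu$ percolates.
\end{prop}

\noindent{\bf The construction.} Let $W\ge\rho$ be a large integer, to be chosen later, and put
\[
D=(2\rho+1)^d,\qquad r=5D,\qquad K=3W(r+1),\qquad N=\Big\lfloor\frac{W^d}{4D(r+1)}\Big\rfloor .
\]
We assume that $N\ge2$, so that $W^d>4r$. In this section $C$ denotes constants which depend only on $d,s,\rho$, while $C_W$ may also depend on $W$.

Suppose that $\EE q^{-s}\le1+\eta$. Call a slab {\it bad} if its quality is less than $1-\eta^{1/3}$, and {\it good} otherwise. Since $1-q^s\ge(s\wedge1)(1-q)$, we have
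\begin{equation}\label{badweight}
(1-q)q^{-s}\le C(q^{-s}-1),\qquad\text{and so}\qquad\EE[q^{-s};\text{bad}]\le C\eta^{2/3}.
\end{equation}

We define a new scheme with $L'=WL$. Its seeds are the unions of old seeds taken from at least half of the $W^d$ old boxes contained in the new box. Its stopping time $\si'$ is the end of the first run of $K$ consecutive good slabs, which is finite if $\eta$ is small. Let $q'$ be its quality.

\begin{lemma}\label{step}
One can choose $W$, and then $\eta_0$, so that $\EE q^{-s}\le1+\eta$ with $\eta\le\eta_0$ implies $\EE(q')^{-s}\le1+\eta/2$.
\end{lemma}

\begin{proof}
Let $\La=[-W,2W)^d\cap\ZZ^d$. It indexes the old boxes which make up the $3^d$ new boxes around the origin. Start from a new seed, and declare {\it active} those $x\in\La$ whose boxes contribute an old seed to it. In each slab, test whether the seed of each active $x$ succeeds. If it does, all $y\in\La$ with $|y-x|\le1$ are active for the next slab. Each active $y$ keeps one of the seeds so produced, chosen by a fixed rule. An unsuccessful test is called a {\it failure}.

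The paths used here stay within distance $\rho\le W$ of $\La$, in units of old boxes. They therefore stay in the region allowed by the new scheme. The new seed succeeds if at most $r$ points of $\La$ are inactive at time $\si'$. We use two observations.

\smallskip
(1) Consider $K$ consecutive slabs. Suppose either that more than $r$ points are active initially and there are at most $r$ failures, or that some point is active initially and there is no failure. Then at most $r$ points are inactive at the end. Indeed, an active point stays active until it fails, so some point is active throughout. Among the $r+1$ consecutive groups of $3W$ slabs, one has no failure. At its end all of $\La$ is active, and at most $r$ points are lost afterwards.

\smallskip
(2) Given $\om$ and the past, the tests in one slab at points which are congruent modulo $2\rho+1$ are independent. There are $D$ congruence classes, so among more than $r$ failures, six occur in the same class. Consequently, in any given collection of at most $2K$ good slabs, the probability of more than $r$ failures is at most $(2K|\La|)^6\eta^2$. The probability of at least one failure is at most $2K|\La|\eta^{1/3}$. These bounds also hold conditionally on what happened before those slabs.

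\smallskip
Let $b$ be the number of bad slabs before $\si'$. Each of them is preceded by a run of fewer than $K$ good slabs, and the last is followed by exactly $K$ good slabs. In what follows $\eta$ is small in terms of $W$.

\smallskip
\noindent{\it Case $b=0$.} By (1) and (2), $1-q'\le C_W\eta^2$. Hence $(q')^{-s}-1\le C_W\eta^2$.

\smallskip
\noindent{\it Case $b=1$.} Let $q$ denote the quality of the bad slab. If at most $r$ failures precede it, then at least $W^d/4$ points are active when it begins. Among them we can find $r+1$ disjoint groups of $N$ points, all in one congruence class. A given group has no successful test with probability at most $(1-q)^N$. Using the two alternatives in (1), we obtain
\begin{equation}\label{onebad}
1-q'\le C_W\eta^2+(r+1)(1-q)^N,\qquad q'\ge\tfrac12\big(1-(1-q)^N\big).
\end{equation}
We claim that
\begin{equation}\label{gain}
(q')^{-s}-1\le C_W\eta^2+CN^{-s}(q^{-s}-1).
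\end{equation}
If $Nq\le1$, the second bound in \eqref{onebad} gives $q'\ge Nq/4$, and \eqref{gain} follows because $q\le1/2$. If $Nq>1$, it gives $q'\ge1/4$, so that $(q')^{-s}-1\le C(1-q')$. In that case \eqref{gain} follows from the first bound in \eqref{onebad}, from \eqref{badweight}, and from
\[
(1-q)^N\le(1-q)e^{-Nq/2}\le C(1-q)(Nq)^{-s}.
\]
The bad slab has $K$ possible positions. Therefore
\[
\EE\big[(q')^{-s}-1;\,b=1\big]\le C_W\eta^2+CKN^{-s}\eta .
\]

\noindent{\it Case $b\ge2$.} It suffices that one fixed, initially active point succeeds in every slab before the final run, and that there is no failure in the final run. As $(1-\eta^{1/3})^K\ge1/2$, this gives $q'\ge\frac12\prod(q_i/2)$, the product being over the bad slabs. Their positions can be chosen in $K^b$ ways. By \eqref{badweight} and independence,
\[
\EE\big[(q')^{-s};\,b\ge2\big]\le2^s\sum_{b\ge2}\big(CK\eta^{2/3}\big)^b\le C_W\eta^{4/3}.
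\]

Adding the three cases, we arrive at
\[
\EE(q')^{-s}-1\le CW^{1-ds}\eta+C_W\eta^{4/3}.
\]
Since $ds>1$, we can choose $W$ so that the first term is at most $\eta/4$, and then $\eta_0$ so that the second is also.
\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}]
Iterating Lemma \ref{step}, we get for each $j\ge0$ a scheme of level $j$ with $\EE q^{-s}\le1+2^{-j}\eta$. For this scheme $\EE(1-q)\le2^{-j}\eta/s$. Start with one seed of level $j$ in the box at the origin, and run the above exploration through $K$ slabs of level $j$. Except on an event of $\PP$-probability at most $K|\La|2^{-j}\eta/s$, there is no failure. Then all of $\La$ becomes active, and we have reached a seed of level $j+1$ at the origin. The layers above this stopping time are independent of the past and have their original law, so we can continue at level $j+1$. Summing over $j$ proves the proposition with $C_0=2K|\La|/s$, after a further decrease of $\eta_0$. As a seed is a finite set, $\Theta>0$.
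\end{proof}

\begin{coro}\label{moment}
Let $\cN=\{-1,1\}^d$ and $s>1/d$. There is an $\eta>0$ such that every law on $[0,1]$ with $\EE p_1^{-s}\le1+\eta$ percolates.
\end{coro}

\begin{proof}
Take $L=\rho=2$, and let the seeds be the single points. Group the layers in pairs, and let $\si$ be the end of the first pair in which both parameters are at least $1-\sqrt\eta$. In such a pair, $x$ is connected to all the points $x+2y$, $|y|\le1$, with probability at least $1-C\sqrt\eta$. In any pair, $x$ is connected to itself with probability at least the product of the two parameters. As in \eqref{badweight}, $\EE[p_1^{-s};\,p_1<1-\sqrt\eta]\le C\sqrt\eta$. Hence
\[
\EE q^{-s}\le(1-C\sqrt\eta)^{-s}\sum_{j\ge0}(C\sqrt\eta)^j,
\]
which tends to $1$ with $\eta\to0$.
\end{proof}

\noindent{\bf Remark.} For the two-point law, with $p_G$ close to one in terms of $s$, Corollary \ref{moment} gives percolation whenever $\de\le cp_B^s$. In the other direction, Theorem \ref{criterion} with $n=1$ gives exponential decay when $\de>2p_B^{1/d}$.

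\section{Bonds of long range. Proof of Theorem \ref{longrange}}\label{long}

We have $M_1\le\la m_1$. If $\la<\la_*$, then $\EE M_1^{-1/d}>1$, and Theorem \ref{criterion} shows that $\Theta_R(\la)=0$.

From now on $\la>\la_*$. Choose $s>1/d$ and $\ka\in(0,1)$ so that $z_n=(1-\ka)^d\la m_n$ satisfies $\EE z_1^{-s}<1$. Put
\[
\Pi_k=z_1\cdots z_k,\qquad Y_T=\sum_{k=0}^T\Pi_k^{-1},\qquad Y=\lim_{T\to\infty}Y_T .
\]
Then $\EE Y^s<\infty$, by subadditivity if $s\le1$ and by Minkowski's inequality if $s>1$. In particular $\Pi_T\to\infty$ a.s.

We shall use Proposition \ref{finite} with
\[
\rho=\lceil7/\ka\rceil+1,\qquad L=\lfloor\ka RT/6\rfloor,
\]
and with all $N$-point subsets of $Q_0$ as seeds. Here $N$ and $T$ are new parameters, and $R$ will be taken large last. A path of $T$ steps from $Q_0$ automatically stays in $\bigcup_{|x|\le\rho}Q_x$. Note that $\rho$, and hence $\eta_0$ and $C_0$, do not depend on $N$, $T$ or $R$.

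\medskip
\noindent{\bf Steering.} Fix $y$ with $|y|\le1$. Let $c$ be the centre of $Q_y$ and $k=\lfloor\ka R\rfloor$. Call the step from $x$ to $x+e$ {\it allowed} if, for each coordinate $i$,
\[
e_i\in[-R,R-k]\ \text{ when }x_i\ge c_i,\qquad e_i\in[-R+k,R]\ \text{ when }x_i<c_i .
\]
Each vertex has $(2R+1-k)^d\ge(1-\ka)^d(2R+1)^d$ allowed steps. Consider the branching random walk in which each particle of generation $n-1$ sends a child along each allowed step independently with probability $p_n$. We need three facts about it. They hold for fixed $\om$, uniformly in $\om$.

\smallskip
(1) {\it Size.} Let $Z_T$ be the number of descendants of one particle in generation $T$. The offspring laws are binomial, with mean at least $z_n$ and variance at most the mean. By orthogonality of the increments of the martingale $Z_n/E_\om Z_n$,
\[
\frac{E_\om Z_T^2}{(E_\om Z_T)^2}\le\sum_{n=0}^T\frac1{E_\om Z_n}\le Y_T .
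\]
The Paley--Zygmund inequality gives $P_\om(Z_T\ge\Pi_T/2)\ge1/(4Y_T)$.

\smallskip
(2) {\it Position.} Order the children of each particle at random. Given the genealogical tree, the positions along any line of descent form a walk with uniformly chosen allowed steps. We claim that if this walk starts in $Q_0$, it is outside $Q_y$ at time $T$ with probability at most $C/T$, where $C=C(d,\ka)$.

Let $X_t$ be one coordinate of the position relative to $c$, and let $U_t$ be its martingale part, with $U_0=0$. The drift is $k/2$ towards zero. For large $T$ and $R$ we have $|X_0|\le2L\le Tk/2$ and $L\ge12R$. Suppose that $X_T\ge L/3$. If $X_t\ge0$ for all $t$, then $U_T\ge L/3$. Otherwise let $t<T$ be the last time with $X_t<0$. Then $X_{t+1}\le R$, and $U_T-U_{t+1}\ge L/3-R\ge L/4$. In both cases $\max_{t\le T}|U_t|\ge L/8$, and the same holds if $X_T\le-L/3$. By Doob's inequality this has probability at most $64TR^2/L^2$, which proves the claim.

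\smallskip
(3) {\it Collisions.} Start with at most $N$ particles at distinct points. As long as no two particles occupy the same vertex, they use different bonds, and the branching random walk can be built from the open steps of the percolation model. Two given particles place a child on a common vertex with probability at most $(2R+1)^dp_n^2=O(R^{-d})$. For fixed $N$ and $T$, the second moment of the population is bounded in $R$. So the probability of a collision up to time $T$ tends to zero as $R\to\infty$.

\medskip
\noindent{\bf The initial scheme.} Cut time into {\it periods} of $T$ layers. Let $\beta\in(0,1)$. Call a period {\it good} if the variables $Y_T$ and $\Pi_T$, computed from its own layers, satisfy $Y_T\le1/\beta$ and $\Pi_T\ge2N$. Given $\alpha\in(0,1/4)$, choose $N$ with
\[
3^d(1-\beta/4)^N\le\alpha/2 .
\]
For fixed $T$ the variable $Y_T$ is bounded. Apply (2) to one, or to $N$, particles of generation $T$, selected by looking only at the tree. Then (1)--(3) show that the following hold for all large $T$ and all $R\ge R_0(T)$.

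\begin{itemize}
\item[(a)] In any period, a given point of $Q_0$ is connected to some point of $Q_0$ with probability at least $1/(8Y_T)$.
\item[(b)] In a good period, a given point of $Q_0$ is connected to a seed of $Q_0$ with probability at least $1/(8Y_T)$.
\item[(c)] In a good period, a given seed of $Q_0$ is connected to a seed of every $Q_y$, $|y|\le1$, with probability at least $1-\alpha$.
\end{itemize}
For (c) we use a union bound over the $3^d$ targets. For each target, the $N$ initial particles independently have at least $N$ descendants with probability at least $\beta/4$.

Group the periods in pairs, and let $\si$ be the end of the first pair consisting of two good periods. Let $j$ be the number of earlier pairs. If $j=0$, then $q\ge1-2\alpha$ by (c). If $j\ge1$, we use (a) in the first $2j$ periods, then (b), and then (c). This gives
\[
q\ge\frac12\prod_{i=1}^{2j+1}\frac1{8Y_T^{(i)}},
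\]
where $Y^{(i)}_T$ refers to the $i$-th period. Put
\[
A=\EE(8Y)^s,\qquad B=\EE\big[(8Y)^s;\ Y>1/\beta\text{ or }\Pi_T<2N\big].
\]
Since the periods are independent,
\[
\EE q^{-s}\le(1-2\alpha)^{-s}+2^sA\sum_{j\ge1}(2AB)^j .
\]

Let $0<\eta\le\eta_0$. Choose $\alpha$ and $\beta$ small, then $N$ as above, and then $T$ large. By dominated convergence the right side becomes at most $1+\eta$. Proposition \ref{finite} and translation invariance now yield the following statement.

\smallskip
\noindent$(*)$ There is an $N$ such that, for all large $T$ and all $R\ge R_0(T)$, any $N$ points in a cube of side $L$ are connected to infinity with $\PP$-probability at least $1-C_0\eta$.

\medskip
\noindent{\bf The limit.} Let $(\widehat Z_t)$ be the Poisson branching process in the statement of the theorem. The argument in (3), with all steps allowed, shows that $|\xi_t|$ converges in law to $\widehat Z_t$ for each fixed $t$. Hence
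\[
\limsup_{R\to\infty}\Theta_R(\la)\le\inf_t\PP(\widehat Z_t>0)=\Theta_\infty(\la).
\]
Under $\PP$ the process $\widehat Z$ is a Markov chain which can jump to $0$ from every state. So it tends to infinity whenever it survives. With $N$ as in $(*)$, choose $t$ such that $\PP(\widehat Z_t\ge N)\ge\Theta_\infty(\la)-\eta$, and then $T$ so large that $L>2Rt$. The set $\xi_t$ then lies in a cube of side $L$, and the layers above $H_t$ are independent of it. By $(*)$,
\[
\liminf_{R\to\infty}\Theta_R(\la)\ge(\Theta_\infty(\la)-\eta)(1-C_0\eta).
\]
Let $\eta\to0$. Finally, the second moment bound in (1) applies to $\widehat Z$ as well, and gives $\Theta_\infty(\la)\ge\EE(1/Y)>0$.\qed

\end{document}
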